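# Approximately counting colourings of bipartite graphs is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q\ge3$ and $\Delta>q$, it is NP-hard to approximate the number of proper $q$-colourings of a bipartite graph of maximum degree at most $\Delta$. This holds even for an exponential approximation factor and graphs of large girth. Previously only #BIS-hardness was known, even without a degree bound. The result extends to the antiferromagnetic Potts model with edge weight below $1-q/\Delta$. We encode a graph by its bipartite double cover, and we show that colourings can lock the two sheets together. The same construction disproves Zhao's 2011 conjecture on colourings of double covers for every $q\ge3$.

## 1. Introduction

For $q\ge3$ and $0\le b<1$, let
$$Z(G)=\sum_{\sigma:V(G)\to[q]}b^{\#\{uv\in E(G):\,\sigma(u)=\sigma(v)\}}.$$
This is the partition function of the antiferromagnetic Potts model. For $b=0$ it counts proper $q$-colourings.

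### Previous results

Let #BIS be the problem of counting independent sets in bipartite graphs. Approximating it is not known to be NP-hard; see [12] for a recent subexponential algorithm.

- Dyer, Goldberg, Greenhill and Jerrum [5] showed that approximately counting $q$-colourings of bipartite graphs is #BIS-hard. They left its exact complexity open.
- Goldberg and Jerrum [9] showed that it is at least as hard as approximating the ferromagnetic Potts model, which is also only known to be #BIS-hard [8].
- Galanis, Štefankovič, Vigoda and Yang [7] proved #BIS-hardness for bipartite graphs of maximum degree $\Delta$ when $q\le\Delta/(2\ln\Delta)$. They asked for an extension to all $q<\Delta$.
- Without the bipartite restriction, Galanis, Štefankovič and Vigoda [6] proved inapproximability, unless NP = RP, on triangle-free $\Delta$-regular graphs when $b<1-q/\Delta$ and $q$ is even. They left odd $q$ open.

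### New results

**Theorem 1.** *Fix $q\ge3$, $\Delta>q$, $g\ge3$ and $0\le b<1-q/\Delta$. There is $\varepsilon>0$ such that it is NP-hard to approximate $Z(G)$ within a factor $e^{\varepsilon|V(G)|}$ on bipartite graphs of maximum degree at most $\Delta$ and girth at least $g$.*

An NP oracle suffices to approximate any function in #P. Hence counting $q$-colourings of bipartite graphs is equivalent to #SAT under approximation-preserving reductions, and it has no FPRAS unless NP = RP. This settles the problem from [5] and answers the question from [7] with a stronger conclusion. It also covers odd $q$ in the range of [6], for graphs of maximum degree $\Delta$ rather than regular graphs.

The range is nearly optimal: for $q\ge\Delta+3$ there is an FPRAS for colourings of graphs of sufficiently large girth [2]. We do not treat $\Delta\le q\le\Delta+2$.

Zhao [16, Conjecture 5.1] conjectured that $Z(G)^2\le Z(G\times K_2)$ for proper colourings. He proved this for $q$ large in terms of $G$, and Lee, Oh and Seo [11] proved it for several families of graphs. The conjecture fails for every $q\ge3$.

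**Theorem 2.** *With the parameters of Theorem 1, there are graphs $X,Y$ of maximum degree at most $\Delta$ and girth at least $g$ such that*

*(a) $Z(X\times K_2)<Z(X)^2$;*

*(b) $Y$ is bipartite and has a 2-lift $\widetilde Y$ with $Z(\widetilde Y)>Z(Y)^2$.*

### The idea

The last step of our reduction resembles the argument of Zhao [15], who replaces an arbitrary graph $H$ by the bipartite graph $H\times K_2$. Its independent sets are the pairs $(A,B)$ of vertex sets with no edge of $H$ between $A$ and $B$. His swapping involution shows that these include a copy of all pairs of independent sets of $H$.

For a computational reduction there are too many such pairs, and we would like to impose $A=B$. This constraint joins $(v,0)$ to $(v,1)$, so it respects the bipartition, but it is attractive. We show that colourings can produce both attraction and repulsion across a bipartition.

The main work is to build an on/off switch of degree at most $\Delta$ (Sections 3–5). Using a first-order phase transition as a switch is an idea of Goldberg and Jerrum [8]. Using random bipartite graphs as gadgets follows Sly [13], Sly and Sun [14], and [6]. Unlike those papers, we never determine the phases of the random graph, which was the obstacle for odd $q$. Our gadgets come from compactness arguments. They have constant size, but we give no explicit bound on it.

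## 2. Gadgets and spins

Fix $q,\Delta,g,b$ as in Theorem 1. Let $W(c,c')=b$ if $c=c'$, and $W(c,c')=1$ otherwise. Put
$$w=1-\frac{1-b}{q},\qquad \theta=\frac{1-b}{q-1+b}\le\frac1{q-1}.$$
The hypothesis $b<1-q/\Delta$ says exactly that
$$(\Delta-1)\theta>1.\tag{1}$$

Give $\mathbb R^q$ the inner product $\langle x,y\rangle=\frac1q\sum_cx_cy_c$, with norm $|x|$. Let
$$\mathbb V=\Big\{x:\sum_cx_c=0\Big\},\qquad \Sigma=\{x\in\mathbb V:x_c\ge-1\text{ for all }c\}.$$
A point $x\in\Sigma$ represents the colour distribution $p_x(c)=(1+x_c)/q$. Write $\nu_x$ for the uniform law on the orbit of $x$ under $S_q$.

We have $\sum_{c'}W(c,c')p_x(c')=w(1-\theta x_c)$. Colour the leaves of a path or star independently, and colour its other vertices uniformly. The expected product of $W/w$ over its edges is then
$$1+(-\theta)^\ell\langle x,y\rangle\tag{2}$$
for a path of length $\ell$ with end laws $p_x,p_y$, and
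$$\frac1q\sum_c\prod_{i=1}^j(1-\theta x^i_c)\tag{3}$$
for a star with leaf laws $p_{x^1},\dots,p_{x^j}$. Define
$$F_j(x)=\frac1q\sum_c(1-\theta x_c)^j\ge1 .$$
Then $F_1=1$ and $F_2=1+\theta^2|x|^2$. By Newton's identities, $F_2(x),\dots,F_q(x)$ determine the orbit of $x$.

A **gadget** is a bipartite graph of maximum degree at most $\Delta$ and girth at least $g$, with a list of distinct vertices called **ports**. The ports lie on one side and have degree at most $\Delta-1$. The **port law** is the joint law of their colours under the Gibbs measure.

A probability measure $\mu$ on $\Sigma$ is **realizable** if, for every $r$, the law
$$\mu^{[r]}=\int p_x^{\otimes r}\,d\mu(x)$$
is a limit of port laws. Realizable measures are $S_q$-invariant and form a weakly closed set. We may require the ports to be pairwise at distance at least $g$: start with many more ports, and use the degree bound to select a separated subset.

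**Gluing.** Take finitely many gadgets with separated ports, approximating realizable laws $\mu_s$. Place the ports of each gadget on a chosen side. Attach paths, and stars with at most $\Delta$ leaves, by identifying their leaves with ports. Use each port at most once and respect the sides.

The result is bipartite and has maximum degree at most $\Delta$. Its girth is at least $g$, since every new cycle passes through a gadget between two distinct ports.

Each gadget interacts with the rest of the graph only through its ports. As the approximations improve, the glued system therefore converges to the following one.

- Each gadget becomes a **spin** $x_s\in\Sigma$.
- The spins have law $\prod_s\mu_s$, reweighted by the factors (2) and (3).
- Given the spins, the unused ports are independent, and those of $s$ have law $p_{x_s}$.

The limiting normalization is positive, because colouring one side 1 and the other side 2 has positive weight.

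Taking $\lfloor J\theta^{-\ell}\rfloor$ paths of length $\ell$ and letting $\ell\to\infty$, we can uniformly approximate, for any $J\ge0$, the **couplings**
$$e^{J\langle x_s,x_t\rangle}\quad(\text{same side, }s=t\text{ allowed}),\qquad e^{-J\langle x_s,x_t\rangle}\quad(\text{opposite sides}).\tag{4}$$
In particular, realizability is preserved when $\mu$ is reweighted by $F_j$ with $j\le\Delta$, or by $e^{J|x|^2}$.

## 3. Breaking the colour symmetry

**Proposition 3.** *There is $a\ne0$ such that $\nu_a$ is realizable.*

*Proof.* For a vertex $v$, let $\xi_v\in\Sigma$ represent the point mass at its colour, so $|\xi_v|^2=q-1$. For a gadget, let $\bar\xi$ be the average of $\xi_v$ over its ports.

**Step 1.** We claim that, for some $\epsilon>0$, there are gadgets with arbitrarily many ports and $\mathbb E|\bar\xi|^2\ge\epsilon$. Suppose not.

Take $\Delta$ independent uniform perfect matchings between two $n$-sets. Expose them in turn, one pair at a time, choosing a uniform unmatched vertex on each side. Add the pair as an edge unless its ends are currently at distance less than $g$. Call the final graph $G_n$.

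Suppose $r$ vertices on each side are still unmatched in the current matching. Each of these two sets is a valid set of ports; call their averages $\bar\xi_L$ and $\bar\xi_R$. Given the current graph, the next step multiplies $Z$ in expectation by at most
$$w\big(1-\theta\,\mathbb E\langle\bar\xi_L,\bar\xi_R\rangle\big)+\Delta^g/r.$$
By our supposition and Cauchy–Schwarz, this is $w+o(1)$ as $r\to\infty$, uniformly over all graphs. Also, no step increases $Z$. Hence
$$\limsup_n\tfrac1n\log\mathbb EZ(G_n)\le2\log q+\Delta\log w.\tag{5}$$

Since $W\le1$, $Z(G_n)$ is at least the partition function of the multigraph formed by all the matchings. Let $\omega_0=W/(q^2w)$, a distribution on $[q]^2$. Let $\omega$ be a distribution with the same support, with marginals $\omega',\omega''$. Count only the colourings in which every matching has empirical colour-pair distribution $\omega+o(1)$. By Stirling's formula, the lower limit of $\frac1n\log\mathbb EZ(G_n)$ is at least
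$$\mathrm{Ent}\,\omega'+\mathrm{Ent}\,\omega''+\Delta\Big(\mathrm{Ent}\,\omega-\mathrm{Ent}\,\omega'-\mathrm{Ent}\,\omega''+\sum\omega\log W\Big),$$
where Ent is Shannon entropy. In terms of relative entropy, this equals
$$2\log q+\Delta\log w+(\Delta-1)\big(D(\omega'\|p_0)+D(\omega''\|p_0)\big)-\Delta D(\omega\|\omega_0).\tag{6}$$

Take a unit vector $f\in\mathbb V$ and set $\omega(c,c')=\omega_0(c,c')(1+t(f_c-f_{c'}))$. Its marginals are $p_{\pm t(1+\theta)f}$. Each has relative entropy $\frac12t^2(1+\theta)^2+O(t^3)$, while $D(\omega\|\omega_0)=t^2(1+\theta)+O(t^3)$. So (6) exceeds the right side of (5) by
$$t^2(1+\theta)\big((\Delta-1)\theta-1\big)+O(t^3).$$
By (1), this is positive for small $t>0$. The contradiction proves the claim.

**Step 2.** In the gadgets from Step 1, call a port $v$ *good* if $\mathbb E\langle\xi_v,\bar\xi\rangle\ge\epsilon/2$. At least an $\epsilon/(2q)$ fraction of the ports are good. By Cauchy–Schwarz, the average of $\xi_v$ over any nonempty set of good ports has expected squared norm at least $\epsilon^2/(4q)$.

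Fix $r$. By Ramsey's theorem, a large enough gadget has a list of $r$ good ports such that, for each $j\le r$, the laws of all increasing $j$-tuples agree within $1/r$ in total variation. Let $r\to\infty$ along a subsequence. The colours converge in law to an infinite sequence whose law is unchanged on passing to any subsequence.

By the de Finetti–Ryll-Nardzewski theorem [10, Theorem 1.1], such a sequence is a mixture of i.i.d. sequences. Its mixing measure $\mu$ is realizable by construction. The law of large numbers gives $\int|x|^2d\mu\ge\epsilon^2/(4q)$.

**Step 3.** Reweight $\mu$ by $F_2^N$ and take a limit point as $N\to\infty$. The result is realizable and is supported on points of a single nonzero norm. Repeat with $F_3,\dots,F_q$, which is allowed because $q\le\Delta$. All these functions are constant on the final support, so that support is one nonzero orbit. ∎

## 4. A switch

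Call $y\in\Sigma\setminus\{0\}$ a **switch** if
$$\mu_{y,t}=\frac{\delta_0+t\nu_y}{1+t}$$
is realizable for every $t>0$. In that case $\nu_y$ is realizable too.

Call $x\in\mathbb V\setminus\{0\}$ **balanced** if all $|x_c|$ are equal; this requires $q$ to be even. We need a switch that is not balanced, and the next lemma is used only for that purpose.

**Lemma 4.** *Let $\Pr(X_n=j-n/2)=\binom nj^2/\binom{2n}n$ and $M_n(t)=\mathbb Ee^{tX_n}$. Then $M_n'(t)/M_n(t)\le t\operatorname{Var}X_n$ for $t\ge0$.*

*Proof.* We have $M_n(t)=P_n(\cosh(t/2))$, where
$$P_n(c)=\binom{2n}n^{-1}[z^0]\,(2c+z+z^{-1})^n.$$
Thus $P_n(1)=1$ and $P_n'=\kappa_nP_{n-1}$, with $\kappa_n=n^2/(2n-1)$. In particular $\operatorname{Var}X_n=\kappa_n/4$. For $n\ge2$,
$$\kappa_n-\kappa_{n-1}=\frac12-\frac1{2(2n-1)(2n-3)}\ge\frac13 .$$

Put $D_n=P_n-\frac{c+2}3P_{n-1}$. Then $D_n(1)=0$ and $D_1=\frac23(c-1)$. For $n\ge2$ and $c\ge1$ we have $D_n'\ge\kappa_{n-1}D_{n-1}$. By induction, $D_n\ge0$ on $[1,\infty)$. With $u=t/2$,
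$$\frac{M_n'}{M_n}=\frac{\kappa_n}2\sinh u\,\frac{P_{n-1}}{P_n}\le\frac{\kappa_n}2\cdot\frac{3\sinh u}{2+\cosh u}\le\frac{\kappa_nu}2 .$$
The last step uses $3\sinh u\le u(2+\cosh u)$, which holds coefficientwise. ∎

**Proposition 5.** *There is a switch that is not balanced.*

*Proof.* Given $a\ne0$ with $\nu_a$ realizable, we construct a switch $y$, and we show that $y$ is not balanced if $a$ is balanced. This suffices. Start from Proposition 3; if the resulting switch is balanced, repeat the construction with that switch as $a$.

**Step 1: mean-field potentials.** Let $K$ be the convex hull of the orbit of $a$. Since $S_q$ acts irreducibly on $\mathbb V$, the origin is interior to $K$. Define
$$\Psi(h)=\log\int e^{\langle h,z\rangle}d\nu_a(z),\qquad\psi=\nabla\Psi,\qquad I(x)=\sup_{h\in\mathbb V}\big(\langle h,x\rangle-\Psi(h)\big).$$
The map $\psi:\mathbb V\to K$ is injective and $S_q$-equivariant. The rate function $I$ is continuous on the polytope $K$ and positive away from $0$.

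Put $C(x)=\frac1q\sum_cx_c^3$. Up to scalars, $|x|^2$ and $C(x)$ are the only invariant quadratic and cubic forms on $\mathbb V$. So, for some $\chi>0$ and $\gamma\in\mathbb R$,
$$\Psi(x)=\frac\chi2|x|^2+\gamma C(x)+O(|x|^4),\qquad I(x)=\frac{|x|^2}{2\chi}-\frac\gamma{\chi^3}C(x)+O(|x|^4).\tag{7}$$

Take $N$ *core* spins $z_1,\dots,z_N$ with law $\nu_a$, and let $x$ be their average. A *probe* is a new spin $z$ with law $\nu_a$, coupled to each $z_i$ by $e^{\langle z,z_i\rangle/N}$. Its total coupling is $e^{\langle z,x\rangle}$. Place all these spins on one side.

Attach a star to $j$ new probes and integrate the probes out. Since (3) is affine in each argument, this produces the factor $e^{U_j(x)}$, where
$$U_j=j\Psi+\log F_j(\psi)\qquad(1\le j\le q).$$
A path of length 4 between two new probes similarly produces $e^{U_0(x)}$, where
$$U_0=2\Psi+\log(1+\theta^4|\psi|^2).$$

**Step 2: choosing a potential.** The ratios $R_j=U_j/I$ extend to positive continuous functions on $K$. For $\alpha\in\mathbb R^{q+1}$, put $R_\alpha=\sum_j\alpha_jR_j$ and $\rho(\alpha)=\max_KR_\alpha$.

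If $\gamma\ne0$, then (7) gives
$$R_1(x)=\chi^2\Big(1+2\gamma(\chi^{-1}+\chi^{-2})\frac{C(x)}{|x|^2}+O(|x|^2)\Big).$$
If $\gamma=0$, then $U_3$ has cubic term $-\theta^3\chi^3C(x)$ and $I$ has no cubic term. The form $C$ is odd, and it is nonzero because $q\ge3$. So $R_1$ or $R_3$ is not maximized at $0$. Therefore the open cone
$$\{\alpha\in(0,\infty)^{q+1}:\rho(\alpha)>R_\alpha(0)\}$$
is nonempty.

The convex function $\rho$ is differentiable almost everywhere. Choose a point $\alpha$ of differentiability in this cone, scaled so that $\rho(\alpha)=1$. Let $M=\{x\in K:R_\alpha(x)=1\}$, so $0\notin M$.

We claim that $M$ is a single orbit. For $x\in M$, the vector $(R_j(x))_j$ is a subgradient of $\rho$ at $\alpha$. Hence every $R_j$ is constant on $M$, and so is
$$\frac{R_2-2R_1}{R_0-2R_1}=\frac{\log(1+\theta^2|\psi|^2)}{\log(1+\theta^4|\psi|^2)}.$$
This ratio is strictly decreasing in $|\psi|>0$. Indeed, if the denominator is $u$, then the numerator is $\log(1+\theta^{-2}(e^u-1))$, which is strictly concave in $u$ and vanishes at $0$.

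Thus $|\psi|$ is constant on $M$. The identities $\log F_j(\psi)=(R_j-jR_1)I$ show first, with $j=2$, that $I$ is constant on $M$, and then that every $F_j(\psi)$ is constant. So $\psi(M)$ is one orbit, and hence $M$ is the orbit of some $y\ne0$.

**Step 3: tuning to coexistence.** Use $\lfloor L\alpha_j\rfloor$ copies of the $j$th factor, and let $\mu_{N,L}$ be the resulting law of $x$. It is the law of an average of $N$ independent samples from $\nu_a$, reweighted by $\exp(L\sum_j\alpha_jU_j+O(1))$.

Suppose $N\to\infty$ and $L/N\to J$. By Cramér's theorem and Laplace's principle, $\mu_{N,L}$ concentrates near the maximizers of $(JR_\alpha-1)I$. Choose a ball $B$ about $0$ on whose closure $R_\alpha<1$. Then:

- for $J<1$, the only maximizer is $0$;
- for $J=1$, the maximizers are $\{0\}\cup M$;
- for $J>1$ sufficiently close to 1, there is no maximizer in $\overline B$.

So the odds $\mu_{N,L}(B^c)/\mu_{N,L}(B)$ tend to $0$ in the first case and to $\infty$ in the third. Increasing $L$ by one changes the odds by at most a constant factor $A$, independent of $N$ and $L$.

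Given $\tau>0$, we can therefore choose $L_N$ with $L_N/N\to1$ and odds in $[\tau,A\tau]$. A subsequence of $\mu_{N,L_N}$ converges to $\mu_{y,t}$ for some $t\in[\tau,A\tau]$.

This limit is realizable. Take one unused port from each of the first $r$ core spins. The core spins are exchangeable, and $p_x$ is the average of the $p_{z_i}$. Comparing sampling with and without replacement, the law of these ports is within $r^2/N$ of $\mu_{N,L}^{[r]}$ in total variation.

Thus $\mu_{y,t}$ is realizable for arbitrarily small $t>0$. Reweighting by $e^{J|x|^2}$ gives every larger $t$, so $y$ is a switch.

**Step 4: the balanced case.** Suppose $a$ is balanced, and let $x\in K$ be balanced. For $z\sim\nu_a$, the variable $\langle x,z\rangle$ is distributed as a multiple of $X_{q/2}$. Lemma 4 gives $\frac d{dt}\Psi(tx)\le t\chi|x|^2$ for $t\ge0$.

The vector $\psi(x)$ is fixed by the stabilizer of $x$, so it is a multiple of $x$. The multiple is nonnegative by convexity. Consequently
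$$\Psi(x)\le\frac\chi2|x|^2,\qquad I(x)\ge\frac{|x|^2}{2\chi},\qquad|\psi(x)|\le\chi|x|.$$
Moreover,
$$F_j(\psi(x))=\sum_i\binom j{2i}\big(\theta|\psi(x)|\big)^{2i}\le\exp\Big(\binom j2\theta^2|\psi(x)|^2\Big).$$
So each $U_j(x)$, including $U_0(x)$, is at most its quadratic Taylor term, while $I(x)$ is at least its own. Hence $R_\alpha(x)\le R_\alpha(0)<1$, and $x\notin M$. Therefore $y$ is not balanced. ∎

## 5. Making the switch two-valued

**Proposition 6.** *There are an integer $1\le k<q/2$ and $s\in(0,1)$ such that the vectors*
$$y_S=s\Big(\mathbf 1_S-\frac kq\mathbf 1\Big),\qquad S\in\binom{[q]}k,$$
*are switches.*

*Proof.* The set of switches is closed in $\Sigma\setminus\{0\}$. For $1\le j\le\Delta-1$, it is also preserved by the map
$$T_j(x)_c=\frac{(1-\theta x_c)^j}{F_j(x)}-1.$$
To see this, take a gadget for $\mu_{y,t}$ and add $r$ new vertices, each joined to its own $j$ ports. Use the new vertices as ports. Their limiting law is $\mu_{T_j(y),\,t'}^{[r]}$, where $t'=tF_j(y)^r$ can be any positive number.

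Note that $T_1(x)=-\theta x$. Put $T=T_{\Delta-1}$ and $\Lambda=-(\Delta-1)\theta$, so $\Lambda<-1$ by (1). Then
$$T(x)=\Lambda x+\binom{\Delta-1}2\theta^2Q(x)+O(|x|^3),\qquad Q(x)_c=x_c^2-|x|^2.$$

We use the following case of Poincaré's linearization theorem [1, §25]. If an analytic map $T$ fixes $0$ and has derivative $\Lambda\cdot\mathrm{Id}$ there, with $|\Lambda|>1$, then there is an analytic map $\phi(z)=z+O(|z|^2)$ with $T(\phi(z))=\phi(\Lambda z)$ near $0$. Comparing quadratic terms gives
$$\phi(z)=z+\kappa Q(z)+O(|z|^3),\qquad\kappa=\frac{\binom{\Delta-1}2\theta^2}{\Lambda^2-\Lambda}>0.$$
If $z_i\to z$, with $z$ small, and $n_i\to\infty$, then
$$T^{n_i}(\Lambda^{-n_i}z_i)=\phi\big(\Lambda^{n_i}\phi^{-1}(\Lambda^{-n_i}z_i)\big)\longrightarrow\phi(z).\tag{8}$$
In particular, $\phi$ is $S_q$-equivariant.

Let $\mathcal D$ be the closure of $\{y/|y|:y\text{ is a switch}\}$. It is compact, and $T_1$ shows that $\mathcal D=-\mathcal D$.

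For every $v\in\mathcal D$, there are arbitrarily small $t>0$ such that $\phi(tv)$ is a switch. Indeed, take switches $y_i$ with $y_i/|y_i|\to v$. Applying even powers of $T_1$, we may assume $y_i\to0$. Given a small $\tau>0$, choose even $n_i$ with $\Lambda^{n_i}|y_i|\in[\tau,\Lambda^2\tau]$. Now apply (8) to a convergent subsequence of $z_i=\Lambda^{n_i}y_i$.

Let $v$ maximize $C$ on $\mathcal D$. Direct expansion gives
$$\frac{C(\phi(tv))}{|\phi(tv)|^3}=C(v)+3\kappa t\big(|Q(v)|^2-\langle v,Q(v)\rangle^2\big)+O(t^2).$$
By maximality, $Q(v)$ is a multiple of $v$. The coordinates of $v$ then satisfy one quadratic equation, so $v$ takes exactly two values.

If the larger value occurs $k$ times, then $C(v)$ has the sign of $q-2k$. Since $\mathcal D=-\mathcal D$, we have $C(v)\ge0$. If $C(v)=0$, then every point of $\mathcal D$ is a maximizer, hence two-valued with $k=q/2$, hence balanced. This contradicts Proposition 5, so $k<q/2$.

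By equivariance, $\phi(tv)$ is a positive multiple of $v$ for small $t>0$. Choosing a small $t$ for which it is a switch completes the proof. ∎

## 6. Simulating independent sets

Let $P(\lambda,H)=\sum_A\lambda^{|A|}$, summed over the independent sets of $H$.

A **pattern** is a graph $\Phi$ of maximum degree at most 4 with a distinguished perfect matching. The matching edges are **locks** and the other edges are **conflicts**. Let $d(v)\le3$ be the number of conflicts at $v$. Let $H_\Phi$ be the simple graph whose vertices are the locks, two being adjacent when a conflict joins them. A 2-lift of a pattern is again a pattern.

**Proposition 7.** *For all $\lambda,\eta>0$ there are real constants $c_0,\dots,c_3$ and a polynomial-time construction $\Phi\mapsto X(\Phi)$ with the following properties.*

1. *$X(\Phi)$ has $O(|V(\Phi)|)$ vertices, maximum degree at most $\Delta$ and girth at least $g$. It is bipartite if $\Phi$ is.*
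2. *We have*
$$\Big|\log Z(X(\Phi))-\sum_{v\in V(\Phi)}c_{d(v)}-\log P(\lambda,H_\Phi)\Big|\le\eta|V(\Phi)|.$$
3. *If $\widetilde\Phi$ is a 2-lift of $\Phi$, then $X(\widetilde\Phi)$ is a 2-lift of $X(\Phi)$. Moreover, $X(\Phi\times K_2)\cong X(\Phi)\times K_2$.*

The construction uses an arbitrary ordering of the edges at each vertex. In property 3, the lift inherits these orderings.

*Proof.* Let $n=|V(\Phi)|$, and take $k$ and $y_S$ from Proposition 6.

**Step 1: an ideal model.** Give each vertex $v$ a group of $m$ *terminals* for each incident edge. Each terminal takes a value in $\binom{[q]}k$. The terminals of $v$ carry the measure
$$\Gamma_v=\Gamma^{\rm off}+t_v\Gamma^{\rm on}.$$
Under $\Gamma^{\rm off}$ they are independent and uniform. Under $\Gamma^{\rm on}$ they all equal one uniform $k$-set.

Each edge constrains its two groups of terminals:

- a lock requires the $i$th terminals of the two groups to be disjoint, for each $i\le m$;
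- a conflict requires every terminal of one group to be disjoint from every terminal of the other.

Let $Z_0$ be the measure, under $\prod_v\Gamma_v$, of the assignments satisfying all constraints.

Put $\pi=\binom{q-k}k/\binom qk\in(0,1)$, and let $\beta>0$ be the probability that a conflict holds when both ends are off. Given the common sets of the vertices that are on, the constraints are independent and hold with the following probabilities.

| | both ends off | one end on | both on, with sets $S,S'$ |
|---|---|---|---|
| lock | $\pi^m$ | $\pi^m$ | $\mathbf 1[S\cap S'=\varnothing]$ |
| conflict | $\beta$ | $\pi^m$ | $\mathbf 1[S\cap S'=\varnothing]$ |

A union bound over the set of colours used by one group gives
$$\delta:=\frac\beta{\pi^{2m}}\le2^q\left(\max_{k\le j\le q-k}\frac{\binom jk\binom{q-j}k}{\binom{q-k}k^2}\right)^m.$$
Each factor in the numerator is at most $\binom{q-k}k$. Both can attain this value only if $k=q-k$. Since $k<q/2$, we have $\delta\to0$ as $m\to\infty$. Assume from now on that $\delta\le1$.

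Choose
$$\zeta=(\lambda\pi^{m-1})^{1/2},\qquad t_v=\zeta\,(\beta/\pi^m)^{d(v)}.$$
For $U\subseteq V(\Phi)$, let $l(U)$ and $e(U)$ count the locks and conflicts inside $U$. Let $h(U)$ be the probability that independent uniform $k$-sets on $U$ are disjoint along all edges of $\Phi[U]$. Summing over the set $U$ of vertices that are on, the table gives
$$Z_0=\beta^{e(V(\Phi))}\pi^{mn/2}\,Z_*,\qquad Z_*=\sum_U\zeta^{|U|}\pi^{-m\,l(U)}\delta^{e(U)}h(U).$$

We have $h(U)\le\pi^{l(U)}$, with equality when $e(U)=0$. So the term of $U$ is at most
$$\lambda^{l(U)}\zeta^{|U|-2l(U)}\delta^{e(U)},$$
again with equality when $e(U)=0$. It follows that
$$P(\lambda,H_\Phi)\le Z_*\le(1+2\zeta)^{n/2}\sum_{D\subseteq V(H_\Phi)}\lambda^{|D|}\delta^{|E(H_\Phi[D])|}.$$

Split each $D$ into a maximal independent subset and a remainder $D'$. Then $D$ spans at least $|D'|$ edges, so the last sum is at most $(1+\lambda\delta)^{n/2}P(\lambda,H_\Phi)$. Since $\zeta,\delta\to0$, we can fix $m$, independently of $\Phi$, so that
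$$|\log Z_*-\log P(\lambda,H_\Phi)|\le\eta n/2.$$

**Step 2: passing to a graph.** We make four successive approximations. Apart from constant factors for each type of vertex and edge, each changes the logarithm of the partition function by at most $\eta n/8$. All choices are independent of $\Phi$.

*(i) Soften the constraints.* Replace each requirement $S\cap S'=\varnothing$ by the weight $\epsilon^{|S\cap S'|}$. The factor of each edge of $\Phi$ increases by at most $\epsilon$.

There are only four measures $\Gamma_v$, and each is strictly positive. So, conditionally on all other terminals, the terminals of a given edge satisfy its hard constraint with probability at least some fixed $p>0$. No other edge factor involves these terminals. Softening the edges one at a time therefore multiplies the partition function by a factor in $[1,1+\epsilon/p]$ each time. Take $\epsilon$ small.

*(ii) Realize $\Gamma_v$ by spins.* Let $y$ be one of the vectors $y_S$. Represent each terminal by a spin with law $\nu_y$, identifying $S$ with $y_S$. Note that
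$$\langle y_S,y_{S'}\rangle=\frac{s^2}q\Big(|S\cap S'|-\frac{k^2}q\Big).\tag{9}$$
Add a hub spin with law $\mu_{y,t}$, and couple it to every terminal of $v$ by $e^{J\langle\cdot,\cdot\rangle}$.

If the hub is $0$, the terminals are independent and uniform. If the hub is $y_S$, they all equal $S$ with probability tending to 1 as $J\to\infty$. Since $y$ is a switch, for each $J$ we can choose $t$ so that, after coupling, the odds of a nonzero hub are exactly $t_v$. The terminal law then converges to $\Gamma_v/(1+t_v)$. This limit is strictly positive, so the pointwise ratios tend to 1. Fix a large $J$.

*(iii) Realize the couplings by paths.* By (9), the soft constraints are constant multiples of couplings $e^{-J'\langle\cdot,\cdot\rangle}$. Approximate them by odd paths, and approximate the hub couplings by even paths, as in (4).

*(iv) Realize the spins by gadgets.* Each spin now needs a fixed number of ports. Their ideal law is strictly positive, because $s<1$. So we can choose a gadget with separated ports whose port law is within a pointwise factor arbitrarily close to 1 of the ideal law.

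Call the resulting graph $X(\Phi)$. Sharing each edge constant equally between its two ends gives property 2.

Each vertex of $\Phi$ has been replaced by a bipartite graph whose external attachments all lie on one side. Each edge has been replaced by a bundle of odd paths. This gives the bipartiteness assertion and property 3. The degree and girth bounds follow as in Section 2. ∎

## 7. The double cover

For a graph $H$ of maximum degree at most 3, define the pattern $\Phi(H)$ on $V(H)\times\{0,1\}$ as follows. Its conflicts are the edges of $H\times K_2$, and its locks are the pairs $(v,0)(v,1)$. Then $\Phi(H)$ is bipartite for every $H$, and $H_{\Phi(H)}\cong H$.

**Proof of Theorem 1.** There is $\delta_0>0$ such that it is NP-hard to estimate the independence number $\alpha(H)$ of an $n$-vertex cubic graph within $\delta_0n$ [3]. Apply Proposition 7 with $\eta=1$ and $\log\lambda=10/\delta_0$, and let $G=X(\Phi(H))$.

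The graph $G$ is bipartite, satisfies the degree and girth bounds, and has at most $C_0n$ vertices for a constant $C_0$. Since $\lambda^{\alpha(H)}\le P(\lambda,H)\le2^n\lambda^{\alpha(H)}$,
$$\big|\log Z(G)-2nc_3-\alpha(H)\log\lambda\big|\le3n.$$
Take $\varepsilon=1/C_0$. An approximation of $Z(G)$ within $e^{\varepsilon|V(G)|}$ determines $\alpha(H)$ within $4n/\log\lambda<\delta_0n/2$.

The finitely many gadgets, and rational approximations to the constants, do not depend on $H$. So this is a deterministic polynomial-time reduction. ∎

For Theorem 2 we use Zhao's swapping argument [15], in its form for general 2-lifts (compare [4]). A 2-lift $\widetilde H$ is specified by declaring each edge $uv$ to be *straight*, meaning $(u,i)\sim(v,i)$, or *crossed*, meaning $(u,i)\sim(v,1-i)$. Write $i(H)=P(1,H)$.

**Lemma 8.** *We have $i(\widetilde H)\le i(H\times K_2)$. The inequality is strict if some cycle of $H$ has an odd number of straight edges.*

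*Proof.* Classify independent sets by the number, 0, 1 or 2, of occupied vertices above each vertex of $H$. In every lift, the neighbours of a doubly occupied vertex must be empty.

It remains to choose a sheet at each singly occupied vertex. The sheets must agree across crossed edges and differ across straight edges. On each component of singly occupied vertices there are either no solutions or two, related by swapping the sheets.

In $H\times K_2$ all edges are crossed, so there are always two. If some cycle has an odd number of straight edges, there is no solution when every vertex is singly occupied. ∎

**Proof of Theorem 2.** (a) Let $H$ be a bipartite graph of maximum degree at most 3. Let $\widetilde H$ be a 2-lift in which some cycle has an odd number of straight edges. By Lemma 8,
$$i(\widetilde H)<i(H\times K_2)=i(H)^2.$$
For example, $i(C_8)=47<49=i(C_4)^2$.

Form a pattern $\Phi$ with a lock $v_0v_1$ for each $v\in V(H)$. Orient the edges of $H$ arbitrarily. For a straight edge $uv$ add the conflict $u_0v_1$, and for a crossed edge add the conflict $u_0v_0$. Then $H_\Phi\cong H$.

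Label the lock $\{(v_0,i),(v_1,1-i)\}$ of $\Phi\times K_2$ by $(v,i)$. This identifies $H_{\Phi\times K_2}$ with $\widetilde H$. Apply Proposition 7 with $\lambda=1$, and put $X=X(\Phi)$. The constants $c_d$ cancel, giving
$$\left|\log\frac{Z(X\times K_2)}{Z(X)^2}-\log\frac{i(\widetilde H)}{i(H)^2}\right|\le4\eta|V(\Phi)|.$$
For small $\eta$, this proves (a).

(b) The pattern $\Phi(K_3\times K_2)$ is a 2-lift of the bipartite pattern $\Phi(K_3)$. Put $Y=X(\Phi(K_3))$ and $\widetilde Y=X(\Phi(K_3\times K_2))$, again with $\lambda=1$. By the same calculation, as $\eta\to0$,
$$\frac{Z(\widetilde Y)}{Z(Y)^2}\longrightarrow\frac{i(C_6)}{i(K_3)^2}=\frac{18}{16}>1.\qquad∎$$

## References

1. V. I. Arnold, *Geometrical Methods in the Theory of Ordinary Differential Equations*, 2nd ed., Springer, 1988.
2. Z. Chen, K. Liu, N. Mani and A. Moitra, Strong spatial mixing for colorings on trees and its algorithmic applications, FOCS 2023.
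3. M. Chlebík and J. Chlebíková, Complexity of approximating bounded variants of optimization problems, *Theoret. Comput. Sci.* 354 (2006).
4. P. Csikvári, Extremal regular graphs: the case of the infinite regular tree, arXiv:1612.01295.
5. M. Dyer, L. A. Goldberg, C. Greenhill and M. Jerrum, The relative complexity of approximate counting problems, *Algorithmica* 38 (2004).
6. A. Galanis, D. Štefankovič and E. Vigoda, Inapproximability for antiferromagnetic spin systems in the tree non-uniqueness region, *J. ACM* 62 (2015); arXiv:1305.2902.
7. A. Galanis, D. Štefankovič, E. Vigoda and L. Yang, Ferromagnetic Potts model: refined #BIS-hardness and related results, *SIAM J. Comput.* 45 (2016); arXiv:1311.4839.
8. L. A. Goldberg and M. Jerrum, Approximating the partition function of the ferromagnetic Potts model, *J. ACM* 59 (2012).
9. L. A. Goldberg and M. Jerrum, The complexity of approximately counting tree homomorphisms, *ACM Trans. Comput. Theory* 6 (2014); arXiv:1305.6306.
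10. O. Kallenberg, *Probabilistic Symmetries and Invariance Principles*, Springer, 2005.
11. J. Lee, J. Oh and J. Seo, Counting homomorphisms in antiferromagnetic graphs via Lorentzian polynomials, arXiv:2506.13659.
12. J. Liu and Y. Yin, Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time, arXiv:2611.06657.
13. A. Sly, Computational transition at the uniqueness threshold, FOCS 2010.
14. A. Sly and N. Sun, Counting in two-spin models on $d$-regular graphs, *Ann. Probab.* 42 (2014).
15. Y. Zhao, The number of independent sets in a regular graph, *Combin. Probab. Comput.* 19 (2010).
16. Y. Zhao, The bipartite swapping trick on graph homomorphisms, *SIAM J. Discrete Math.* 25 (2011); arXiv:1104.3704.
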